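# Finite-energy solutions of the defocusing supercritical wave equation are not unique and need not conserve energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge5$ and let $p$ be a sufficiently large odd integer. We construct a nonzero finite-energy solution of $\partial_t^2u-\Delta u+u^p=0$ with compact support in space-time. Every continuous nonnegative function of time is the energy of some solution, and uniqueness fails even among solutions of constant energy. The proof is an intermittent convex integration whose building blocks come from a Da Prato–Debussche expansion around a Gaussian wave.

## 1. Introduction

For an odd integer $p$, consider real solutions of
$$\Box u+u^p=0,\qquad \Box=\partial_t^2-\Delta,\qquad z=(t,x)\in\mathbb R^{1+d}.\tag{1}$$
The energy and the energy class are
$$\mathcal H[u](t)=\int\Big(\frac{|\partial_tu|^2+|\nabla u|^2}2+\frac{u^{p+1}}{p+1}\Big)dx,\qquad X=C(\mathbb R;H^1\cap L^{p+1})\cap C^1(\mathbb R;L^2).$$
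Put $\|u\|_X=\sup_t(\|u\|_{H^1}+\|u\|_{L^{p+1}}+\|\partial_tu\|_{L^2})$. For $u\in X$ the function $u^p$ is locally integrable, and (1) is meant in the ordinary sense of distributions.

Segal [Se], Lions [Li] and Strauss [Sa] constructed global weak solutions with $\mathcal H(t)\le\mathcal H(0)$ for all finite-energy data and all $p$. In the supercritical range $p>1+4/(d-2)$, two questions have remained open since then. Are finite-energy solutions unique? Do they conserve energy?

### Previous results

- Uniqueness holds for subcritical $p$ (Ginibre–Velo [GV]). For critical $p$ it holds in $X$ when $d\ge4$ (Planchon [Pl]; Bulut, Czubak, Li, Pavlović and Zhang [BC]), and under a local energy inequality when $d=3$ (Masmoudi–Planchon [MP]).
- For supercritical $p$, Struwe [Su] proved that a classical solution is unique among weak solutions satisfying the energy inequality. See also Majdoub–Masmoudi [MM].
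- The known negative results concern loss of regularity and ill-posedness [Le, IMM], and blow-up of smooth real solutions (Cadiot–Ionescu–Palasek [CIP]; Shao–Wei–Zhang [SWZ], for $d\ge4$ and large odd $p$). They give neither two solutions with the same data nor a change of energy.
- Qu and Zhang [QZ] recently proved non-uniqueness for a semilinear wave equation with a quadratic derivative nonlinearity. As in Christ's work on the Schrödinger equation [Ch], their result is below the energy class, and the nonlinearity has to be defined by a frequency decomposition.

To my knowledge, neither question had been answered for any supercritical pair $(d,p)$.

### New results

Throughout the paper, **$d\ge5$ and $p>10^{14}$ is odd.**

**Theorem 1.** *Let $\bar u$ be a smooth solution of (1) in a nonempty open set $O\subset\mathbb R^{1+d}$. There are nonzero $w\in X$, compactly supported in $O$ and of arbitrarily small norm, such that $\bar u+w$ solves (1) in $O$. In particular, (1) has a nonzero solution in $X$ with compact support in space-time.*

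**Theorem 2.** *(a) For every continuous $e:\mathbb R\to[0,\infty)$ there is a solution $u\in X$ of (1) with $\mathcal H[u](t)=e(t)$ for all $t$.*

*(b) For every $e_0>0$ there are uncountably many solutions in $X$ that coincide for $t\le0$ and have energy $e_0$ at all times.*

So both questions have negative answers. The energy inequality cannot be dropped from weak–strong uniqueness, and for general data even energy conservation does not restore uniqueness. Theorem 1 is local, so it also applies on tori and to the Dirichlet problem in a domain.

The threshold $10^{14}$ is not optimized. I prove nothing for $d=3,4$ or for moderate $p$. The solutions violate the *local* energy inequality, and uniqueness under that condition is not decided here.

### Method

Lü and Zhu [LZ] prove non-uniqueness for the 2D Navier–Stokes equations with white noise by combining two devices:

- the Da Prato–Debussche splitting [DD] into a Gaussian linear solution, a linear corrector driven by its Wick powers, and a remainder;
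- intermittent convex integration [BV, CL], with the error measured only in $L^1$.

We use this combination for the deterministic equation (1). Here the Gaussian field is ours to choose, and it serves as the intermittent building block.

Our perturbations are close to free waves. We build them from eigenfunctions of the five-dimensional torus, which can concentrate strongly. Powers of a free wave resonate with $\Box$, but for a Gaussian superposition of many frequencies the only substantial resonance lies in the first Wiener chaos. A variational choice of eigenfunctions turns that resonance into a frequency shift, in the spirit of Bourgain's use of Wick ordering [B2]. The mean of the nonlinearity then cancels the error.

Before cancelling the error, we concentrate it on a sparse array of thin columns, as in Cioranescu–Murat homogenization [CM]. The mean of the nonlinearity has the sign of the background, so a second kind of block is needed to give the error the right sign.

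## 2. Preliminaries

Implicit constants depend only on $d$ and $p$. The parameter $\mu$ is an integer larger than some $\mu_0(d,p)$. We set
$$s=p-1,\quad \alpha=2/s,\quad \kappa=10^{-3},\quad \nu=\mu^{9/2},\quad \sigma=\nu\mu^{-5}=\mu^{-1/2},$$
$$E(u)=\Box u+u^p,\qquad \|F\|_\Omega=\sup_t\int_{\{x:(t,x)\in\Omega\}}|F(t,x)|\,dx .$$
The symbol $\partial^\beta$ denotes a space-time derivative.

Let $Q=\{(t,x):x\in[0,1]^d,\ 0\le t-x_1\le1\}$. A *box of side $r$* is a set $B=z_0+rQ$. The shear makes every time slice of a boundary layer thin.

For $0<\theta<1/4$, let $B^\theta$ be the concentric box of side $(1-2\theta)r$. A *$\theta$-cutoff* for $B$ is a function $\chi\in C_c^\infty(\operatorname{int}B;[0,1])$ with $\chi=1$ near $B^\theta$ and $|\partial^\beta\chi|\lesssim_\beta(\theta r)^{-|\beta|}$.

**Lemma 3.** *(a) Let $B$ have side $r$. Suppose that at each time meeting $B$, $|F(t,\cdot)|$ is $h\mathbb Z^d$-periodic with mean at most $b$, where $h\le\theta r$. Then $\|F\|_B\lesssim br^d$ and $\|F\|_{B\setminus B^\theta}\lesssim\theta br^d$.*

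*(b) Let $\Omega$ be a finite union of boxes $C$ of side $\ell$ with disjoint interiors. If $\|F\|_C\le\ell^d\inf_CF_0$ for each $C$, then $\|F\|_\Omega\le4\|F_0\|_\Omega$.*

*Proof.* (a) A slice of $B$ lies in a cube of side $r$. A slice of $B\setminus B^\theta$ lies in $2d+2$ slabs of size $\theta r\times r\times\dots\times r$. Cover these sets by period cubes.

(b) We have $\ell^d\inf_CF_0\le\ell^{-1}\iint_CF_0$, and the boxes meeting time $t$ lie in $\{|t'-t|\le2\ell\}$. ∎

Give $\mathbb T^5=(\mathbb R/2\pi\mathbb Z)^5$ its probability measure, with norms $\|\cdot\|_q$. Let $\Pi_n$ be the projection onto the eigenspace $\{-\Delta=n\}$. Its kernel is $K_n(x)=\sum_{|k|^2=n}e^{ik\cdot x}$. By the classical theorem on sums of five squares [Gr], $N_n:=K_n(0)\asymp n^{3/2}$ for $n\ge1$.

The next lemma is a standard circle-method estimate (compare [B1]).

**Lemma 4.** *For $0\le n\lesssim\mu^2$,*
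$$\|\Pi_nF\|_s\lesssim\mu^{3-5/s}\|F\|_1,\qquad \|\Pi_nF\|_s\lesssim\mu^{3/2-5/s}\|F\|_2 .$$

*Proof.* It suffices to prove $\|K_n\|_q\lesssim\mu^{3-5/q}$ for fixed $q>10$. The first bound then follows from Young's inequality with $q=s$. The second follows from $\|\Pi_n\|_{2\to s}^2=\|\Pi_n\|_{s'\to s}\le\|K_n\|_{s/2}$.

Put $G(\theta,y)=\sum_{k\in\mathbb Z}e^{-k^2/\mu^2+2\pi i\theta k^2+iky}$. Then
$$K_n(x)=e^{n/\mu^2}\int_0^1e^{-2\pi in\theta}\prod_{j=1}^5G(\theta,x_j)\,d\theta .$$
By Dirichlet's theorem, $\theta=a/b+\vartheta$ with $(a,b)=1$, $b\le\mu$ and $|\vartheta|\le1/(b\mu)$. Let $Z=\mu^{-2}-2\pi i\vartheta$. Poisson summation gives
$$G=\sqrt{\pi/Z}\,\sum_{l\in\mathbb Z}c_l\,e^{-(y+2\pi l/b)^2/(4Z)},$$
where the normalized Gauss sums satisfy $|c_l|\le\sqrt{2/b}$. Since $\operatorname{Re}(1/Z)\gtrsim b^2$, we get $|G|\lesssim\mu[b(1+\mu^2|\vartheta|)]^{-1/2}$. Also $\|G(\theta,\cdot)\|_2\lesssim\mu^{1/2}$.

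Interpolation and Minkowski's inequality now give
$$\|K_n\|_q\lesssim\mu^{5-5/q}\sum_{b\ge1}b\int_{\mathbb R}[b(1+\mu^2|\vartheta|)]^{-(5/2-5/q)}d\vartheta\lesssim\mu^{3-5/q},$$
because $5/2-5/q>2$. ∎

## 3. The building block

**Proposition 5.** *Let $|m|^s\le\mu^{-5}$ and $\iota\in\{-1,0,1\}$. Put*
$$g(y)=y^p(|\iota|+\iota y)^2,\qquad f(y)=(m+y)^p+g(y).$$
*There are a real $w\in C_c^\infty(\operatorname{int}Q)$ and a number $c=\sigma(b_1m+b_2\iota)$, with positive $b_1,b_2\asymp1$, such that*
$$\|\Box w+\nu f(w)-c\|_Q\le\sigma\mu^{-20\kappa},\tag{2}$$
$$\nu\,\big\||w|^s+|w|^{p+2}\big\|_Q\le\sigma\mu^{\kappa},\tag{3}$$
$$|\partial^\beta w|\le\mu^{\kappa/p+3|\beta|}\qquad(|\beta|\le3).\tag{4}$$

*Proof.* Set
$$\delta=\mu^{-1/12},\qquad\gamma=\delta^2\mu^2,\qquad L=\mu\delta^{-4},\qquad\Theta=\mu^{\kappa/(4p)}.$$
Then $\gamma L^2=\nu$. We first solve $\Box U+\gamma f(U)=\text{const}$ approximately on $[0,2L]\times\mathbb T^5$. We then localize to $LQ$ and rescale.

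**Step 1: spatial profiles.** Let $\mathcal N=\mathbb Z\cap(\mu^2,2\mu^2]$. For $n\in\mathcal N$, let $\mathcal S_n$ be the set of real $\Phi=\Pi_n\Phi$ with $\|\Phi\|_2^2=1/N_n$. Cauchy–Schwarz and Lemma 4 give
$$\|\Phi\|_\infty\le1,\qquad\|\Phi\|_s\lesssim\mu^{-5/s}\qquad(\Phi\in\mathcal S_n).\tag{5}$$
Each function $K_n(\cdot-x_0)/N_n$ lies in $\mathcal S_n$ and is at least $1/2$ where $|x-x_0|\le1/(2\mu)$.

Let $V(\rho)=\mathbb Ef'(\sqrt\rho\,\mathsf g)$, where $\mathsf g$ is a standard real Gaussian. The even-degree coefficients of $f'$ are nonnegative. Hence $V$ is a polynomial with nonnegative coefficients, and
$$\rho^{s/2}\le V(\rho)\lesssim\mu^{-5}+\rho^{s/2}\qquad(0\le\rho\le1).$$
Its primitive $\mathcal V(\rho)=\int_0^\rho V$ is convex on $[0,1]$.

By compactness, choose $(\Phi_n)\in\prod_{n\in\mathcal N}\mathcal S_n$ to maximize
$$\int_{\mathbb T^5}\mathcal V(\rho(x)),\qquad\text{where }\ \rho=\mu^{-2}\sum_{n\in\mathcal N}\Phi_n^2 .$$
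By (5), $\int V(\rho)\lesssim\mu^{-5}$. Comparison with the family $(K_n/N_n)$ gives
$$\mu^{-5}\lesssim\int\mathcal V(\rho)\le\max\rho\int V(\rho).$$
Thus $\max\rho\gtrsim1$. By Bernstein's inequality, $\rho\gtrsim1$ on a ball of radius $\asymp1/\mu$ about some point $x_0$. Consequently
$$\int\rho^{s/2}\asymp\int\rho^{s/2+1}\asymp\mu^{-5}.\tag{6}$$

Now replace a single $\Phi_n$ by any $\Phi\in\mathcal S_n$. Maximality and convexity give $\int V(\rho)(\Phi^2-\Phi_n^2)\le0$. So $\Phi_n$ maximizes a quadratic form on the sphere $\mathcal S_n$, and therefore
$$\Pi_n(V(\rho)\Phi_n)=\eta_n\Phi_n,\qquad\eta_n=N_n\max_{\Phi\in\mathcal S_n}\int V(\rho)\Phi^2\asymp\mu^{-2}.\tag{7}$$
The upper bound on $\eta_n$ uses $|\Phi|\le1$. For the lower bound, take $\Phi=K_n(\cdot-x_0)/N_n$.

**Step 2: time frequencies.** Let $\mathcal A=\mathcal N\cup(-\mathcal N)$ and $J=|\mathcal A|$. For $n\in\mathcal N$ put
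$$\Phi_{-n}=\Phi_n,\qquad\tau_{\pm n}=\pm(n+\gamma\eta_n)^{1/2}.$$
Note that $\gamma\eta_n\asymp\delta^2$. For $\mathbf a\in\mathcal A^k$ let $\tau_{\mathbf a}=\sum_i\tau_{a_i}$. Call $\mathbf a$ *exceptional* if $k\ge2$ and $\operatorname{dist}(\tau_{\mathbf a}^2,\mathbb Z)<\delta$.

We claim that for $2\le k\le p+2$, the proportion of exceptional tuples in $\mathcal A^k$ is $O(\delta)$.

Put $b=\sum_{i<k}\operatorname{sgn}(a_i)\sqrt{|a_i|}$, so that $|b|\lesssim\mu$. Varying $a_1$ shows that $|b|\le\delta\mu$ for a proportion $O(\delta)$ of tuples. Now fix $a_1,\dots,a_{k-1}$ with $|b|>\delta\mu$, and fix the sign of $a_k=\pm n$. Then
$$\tau_{\mathbf a}^2=n+\phi(n)+O(\delta^2),\qquad\phi(n)=b^2\pm2b\sqrt n,\qquad|\phi''|\asymp|b|\mu^{-3}.$$

Van der Corput's test [Mo] bounds an exponential sum of length $N$, whose phase has second derivative of size $\Lambda$, by $O(N\Lambda^{1/2}+\Lambda^{-1/2})$. Hence
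$$S_j:=\sum_{n\in\mathcal N}e^{2\pi ij\phi(n)}=O(\mu\delta^{-1/2})\qquad(1\le j\le1/\delta).$$
The Erdős–Turán inequality [Mo] then gives
$$\#\{n\in\mathcal N:\operatorname{dist}(\phi(n),\mathbb Z)\le2\delta\}\lesssim\delta\mu^2+\sum_{j\le1/\delta}|S_j|/j\lesssim\delta\mu^2 .$$
This proves the claim.

**Step 3: Wick expansion.** Let $\zeta_n$, $n\in\mathcal N$, be independent standard complex Gaussians, and let $\zeta_{-n}=\overline{\zeta_n}$. The real Gaussian field
$$W(t,x)=J^{-1/2}\sum_{a\in\mathcal A}\zeta_ae^{i\tau_at}\Phi_a(x)$$
has variance $\rho(x)$. Write ${:}\zeta_{\mathbf a}{:}$ for the Wick product of $\zeta_{a_1},\dots,\zeta_{a_k}$. The Hermite expansion $f(W)=\sum_k\frac1{k!}\mathbb E[f^{(k)}(W)]\,{:}W^k{:}$ (see [Ja, Ch. 3]) reads
$$f(W)=\sum_{k=0}^{p+2}J^{-k/2}\sum_{\mathbf a\in\mathcal A^k}{:}\zeta_{\mathbf a}{:}\,e^{i\tau_{\mathbf a}t}F_{\mathbf a}(x),\qquad F_{\mathbf a}=\frac{\mathbb Ef^{(k)}(W)}{k!}\prod_{i=1}^k\Phi_{a_i}.\tag{8}$$
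Each $F_{\mathbf a}$ is a trigonometric polynomial of degree $O(\mu)$, independent of $t$.

Let $R=|m|+(J^{-1}\sum_a\Phi_a^4)^{1/4}$. Then $\sqrt\rho\le R\le2$ and $\|R\|_s\lesssim\mu^{-5/s}$. Every monomial of $f$ has degree at least $p$ in $(m,y)$. With Hölder's inequality and (5), this gives
$$|\mathbb Ef^{(k)}(W)|\lesssim R^{(p-k)_+},\qquad\|F_{\mathbf a}\|_1\lesssim\mu^{-5}.\tag{9}$$

Expand $F_{\mathbf a}=\sum_{n\lesssim\mu^2}\Pi_nF_{\mathbf a}$. The operator $\Box$ multiplies the term of (8) indexed by $(\mathbf a,n)$ by $n-\tau_{\mathbf a}^2$. Split
$$f(W)=\bar f+H_{\rm res}+H_{\rm exc}+H_{\rm non}$$
as follows:

- $\bar f=\int\mathbb Ef(W)$ is the term with $k=n=0$.
- $H_{\rm res}$ contains the terms with $k=1$ and $n=|a_1|$.
- $H_{\rm exc}$ contains all terms with $\mathbf a$ exceptional.
- $H_{\rm non}$ contains the remaining terms. They all satisfy $|n-\tau_{\mathbf a}^2|\ge\delta$.

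Each part is real, by the symmetry $\mathbf a\mapsto-\mathbf a$.

The expectation $\mathbb E(m+W)^p$ is $m$ times a quantity between $\rho^{s/2}$ and $O(\mu^{-5}+\rho^{s/2})$. Also $\mathbb Eg(W)=2\iota\,\mathbb EW^{p+1}$. By (6), the number $c:=\nu\bar f$ has the asserted form.

For $0\le j\le40$ define, term by term,
$$U_j=-\gamma\,\Box^{-j}(H_{\rm res}+H_{\rm non}).$$
For $k=1$ we have $F_a=V(\rho)\Phi_a$. By (7) and $|a|-\tau_a^2=-\gamma\eta_{|a|}$, it follows that $-\gamma\Box^{-1}H_{\rm res}=W$. Thus
$$U_1=W+Y,\qquad Y=-\gamma\,\Box^{-1}H_{\rm non}.$$

Each $U_j$ has the form (8), with new coefficients in place of $F_{\mathbf a}$. Let $j\ge1$. The resonant part of a coefficient has $L^s$ norm $O(\delta^{2-2j}\mu^{-5/s})$. By Lemma 4 and (9), the nonresonant part has $L^s$ norm
$$\lesssim\gamma\,\mu^{3-5/s}\mu^{-5}\sum_{\substack{n\lesssim\mu^2\\|n-\tau_{\mathbf a}^2|\ge\delta}}|n-\tau_{\mathbf a}^2|^{-j}\lesssim\delta^{2-j}\mu^{-5/s}.$$

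**Step 4: choice of a sample.** Let $P$ be any real field of the form (8), with coefficients $P_{\mathbf a}$. Put
$$P^\sharp(x)=\Big(\sum_kJ^{-k}\sum_{\mathbf a\in\mathcal A^k}|P_{\mathbf a}(x)|^2\Big)^{1/2}.$$
The $\zeta_a$ are orthonormal, so $\mathbb E|P(t,x)|^2\lesssim P^\sharp(x)^2$. Similarly $\mathbb E|\partial_tP(t,x)|^2\lesssim\mu^2P^\sharp(x)^2$.

All finite moments of a Gaussian polynomial of bounded degree are comparable [Ja, Ch. 5]. Fix an even $N\ge s$, depending only on $p$, with $(\mu L)^{1/N}\le\Theta$. The fundamental theorem of calculus, applied to $P^N$, gives
$$\mathbb E\sup_{0\le t\le2L}|P(t,x)|^N\lesssim\mu L\,P^\sharp(x)^N .$$
Hence, for $q\in\{1,s\}$,
$$\mathbb E\,\Big\|\sup_{0\le t\le2L}|P(t,\cdot)|\Big\|_q^q\lesssim\Theta^q\|P^\sharp\|_q^q.\tag{10}$$

Minkowski's inequality gives $\|P^\sharp\|_s\lesssim\max_{\mathbf a}\|P_{\mathbf a}\|_s$. For the exceptional part, Step 2 and Cauchy–Schwarz give
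$$J^{-k}\sum_{\mathbf a\ \rm exceptional}\ \prod_i\Phi_{a_i}^2\lesssim\delta^{1/2}R^{2k}.$$
By (9), therefore, $H_{\rm exc}^\sharp\lesssim\delta^{1/4}R^p$.

Apply (10) and Markov's inequality to the finitely many fields $Y$, $H_{\rm exc}$ and $\partial_t^iU_j$, where $i\le43$ and $1\le j\le40$. Use Bernstein's inequality for spatial derivatives. We obtain one sample such that, for all $0\le t\le2L$, $1\le j\le40$ and $|\beta|\le43$,
$$\|\partial^\beta U_j(t)\|_s\lesssim\Theta\mu^{|\beta|}\delta^{2-2j}\mu^{-5/s},\qquad\|Y(t)\|_s\lesssim\Theta\delta\mu^{-5/s},\tag{11}$$
$$\|H_{\rm exc}(t)\|_1\lesssim\Theta\delta^{1/4}\mu^{-5}.\tag{12}$$
Fix this sample. The fields have spatial degree $O(\mu)$, so (11) also holds in $L^\infty$ without the factor $\mu^{-5/s}$.

**Step 5: localization.** View these fields as functions on $\mathbb R^{1+d}$ that do not depend on $x_6,\dots,x_d$. Let $\chi$ be a $\delta$-cutoff for $B=LQ$. On tensor products of functions define $\mathsf m(a\otimes U)=aU$ and
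$$\mathcal T(a\otimes U)=2\partial_ta\otimes\partial_tU-2\sum_i\partial_{x_i}a\otimes\partial_{x_i}U+\Box a\otimes U.$$
Then $\Box\,\mathsf m=\mathsf m\,(1\otimes\Box+\mathcal T)$, and $\mathcal T$ commutes with $1\otimes\Box$. Put
$$\tilde w=\sum_{j=0}^{39}\mathsf m(-\mathcal T)^j(\chi\otimes U_{j+1})\in C_c^\infty(\operatorname{int}B).$$
Since $\Box U_{j+1}=U_j$, the sum telescopes:
$$\Box\tilde w=\chi U_0-\mathsf m\mathcal T^{40}(\chi\otimes U_{40}).\tag{13}$$

Each term of $\mathcal T^j$ places at least $j$ derivatives on $\chi$ and at most $j$ on the second factor. Also $\mu/(\delta L)=\delta^3$. So (11) has three consequences:

- The last term of (13) is $O(\Theta\delta^{120-78})=O(\Theta\delta^4\gamma\mu^{-5})$.
- $|\partial^\beta\tilde w|\lesssim\Theta\mu^{|\beta|}$ for $|\beta|\le3$.
- On $B$, the sum $|\tilde w|+|W|+|Y|$ has a spatially periodic majorant $\bar w$ with $\bar w\lesssim\Theta$ and $\|\bar w(t)\|_s\lesssim\Theta\mu^{-5/s}$.

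For $\bar w$ one may take a constant multiple of $|Y|+\sum_{j\le39}\sum_{|\beta|\le j}(\delta L)^{-j}|\partial^\beta U_{j+1}|$.

Since $U_0=-\gamma(f(W)-\bar f-H_{\rm exc})$, identity (13) becomes
$$\gamma^{-1}\Box\tilde w+f(\tilde w)-\bar f=\big[f(\tilde w)-\chi f(W)-(1-\chi)\bar f\big]+\chi H_{\rm exc}+O(\Theta\delta^4\mu^{-5}).$$
On $B^\delta$ the bracket equals $f(W+Y)-f(W)$, which is $O(\Theta\delta(\mu^{-5}+\Theta^2\bar w^s))$. On $B\setminus B^\delta$ it is $O(\mu^{-5}+\Theta^3\bar w^s)$. Lemma 3(a) and (12) give
$$\|\Box\tilde w+\gamma f(\tilde w)-\gamma\bar f\|_B\lesssim L^d\gamma\mu^{-5}\,\Theta^{p+2}\delta^{1/4},$$
$$\big\||\tilde w|^s+|\tilde w|^{p+2}\big\|_B\lesssim L^d\mu^{-5}\Theta^{p+2}.$$

Set $w(z)=\tilde w(Lz)$. We have $\Theta^{p+2}\le\mu^{\kappa/2}$, $\ \delta^{1/4}=\mu^{-1/48}$, $\ 1/48>20.5\kappa$, and $\mu L\le\mu^3$. These give (2)–(4) for large $\mu$. ∎

## 4. One convex integration step

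A smooth function $u$ on $Q$ is *$\lambda$-regular* if $|\partial^\beta u|\le\lambda^{\alpha+|\beta|}$ for $|\beta|\le3$. A *$\lambda$-set* is a finite, possibly empty, union of boxes in $Q$ with disjoint interiors and a common side of at least $1/\lambda$.

A point is *good* for $(u,\lambda)$ if, at that point,
$$|u|\ge\mu^{-\kappa}\lambda^\alpha\qquad\text{and}\qquad u\,E(u)\le0 .$$
Let $\omega=1$ at good points and $\omega=\mu^{10\kappa}$ elsewhere. Define the weighted error
$$M(u,\Omega,\lambda)=\|\omega E(u)\|_\Omega .$$

Blocks with $\iota=0$ will remove error near good points. Blocks with $\iota=\pm1$ will move the other error to good points. Both operations decrease $M$.

**Proposition 6.** *Let $u$ be $\lambda$-regular, let $\Omega$ be a $\lambda$-set, and put $M=M(u,\Omega,\lambda)$. Let*
$$\mu^{-p/10^5}\le\varepsilon\le\mu^{-1},\qquad\lambda'=\lambda\mu^4\varepsilon^{-8}.$$
*There are a $\lambda'$-regular $u'$ with $u'-u\in C_c^\infty(\operatorname{int}\Omega)$ and a $\lambda'$-set $\Omega'\subset\Omega$ such that:*

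1. $M(u',\Omega',\lambda')\le\mu^{-5\kappa}M$;
2. $(\lambda')^{2+\alpha}\|1\|_{\Omega'}\le\mu^9M$;
3. $\|E(u')\|_{\Omega\setminus\Omega'}\lesssim\varepsilon\lambda^{2+\alpha}\|1\|_\Omega$;
4. $\sup_t\mathcal H[u'-u]\le\mu^{10}\lambda^\alpha M$.

*Proof.* The statement is invariant under the scaling $u\mapsto\lambda^{-\alpha}u(\cdot/\lambda)$ of (1), which only dilates the ambient box. So assume $\lambda=1$. Write $E=E(u)$; then $|E|+|\partial E|\lesssim1$.

Put $r=\varepsilon^8$ and $A=(\nu/r^2)^{1/s}$. Then $\lambda'=\mu^4/r\le\varepsilon^{-12}$, and
$$A^p=Ar^{-2}\nu,\qquad1\le A=\mu^{-7\alpha/4}(\lambda')^\alpha,\qquad(\lambda')^\alpha\le\mu^{\kappa/2}.\tag{14}$$

**Step 1: cells.** Subdivide $\Omega$ into boxes $C$, called cells, of a common side $\ell\in[\varepsilon^2/2,\varepsilon^2]$. On each cell, $u$ and $E$ vary by $O(\varepsilon^2)$.

A cell is *active* if $|E|\ge\varepsilon$ throughout it. On every other cell we have $|E|\le2\varepsilon$, and we put $u'=u$ there.

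Fix an active cell $C$.

- If $C$ contains a good point, call that point $z_0$ and set $\iota=0$.
- Otherwise take any $z_0\in C$ and set $\iota=-\operatorname{sgn}E(z_0)$.

Let $e=E(z_0)$ and $m=u(z_0)/A$. Then $\varepsilon\le|e|\lesssim1$, and $|E|\ge|e|/2$ on $C$. Also $|m|^s\le r^2/\nu\le\mu^{-5}$. Let $w$ and $c$ be given by Proposition 5 for $(m,\iota)$.

If $\iota=0$, then $me<0$ and $|m|\ge\mu^{-3\kappa/2}$. If $\iota\ne0$, then $b_2\iota$ dominates $b_1m$ for large $\mu$. In both cases
$$ce<0,\qquad\sigma\mu^{-2\kappa}\le|c|\lesssim\sigma.\tag{15}$$

**Step 2: concentrating the error.** Choose $\psi\in C_c^\infty((0,1)^d;[0,1])$ with $\psi=1$ on $[\mu^{-1},1-\mu^{-1}]^d$ and $|\partial^\beta\psi|\lesssim\mu^{|\beta|}$. Define $h>0$ by
$$|e|h^d=A|c|\,r^{d-2}\textstyle\int\psi.\tag{16}$$
Since $A|c|\le1$ and $d\ge5$, we have $h^d\le\varepsilon^{8d-17}\le\varepsilon^{4d}$. Also $(h/r)^d\gtrsim\mu^{-1}r^{-2}\gg1$. Thus $r\le h\le\varepsilon^4$.

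By (15) and (16), the function
$$\Psi(x)=Ar^{-2}c\sum_{i\in\mathbb Z^d}\psi\big((x-hi)/r\big)$$
has mean $-e$, and $|\Psi|$ has mean $|e|$. Let $v(x)$ be the $h\mathbb Z^d$-periodic solution of $\Delta v=e+\Psi$ with mean zero.

The periodic Green function and its gradient are $O(D^{2-d})$ and $O(D^{1-d})$, where $D=\operatorname{dist}(x,h\mathbb Z^d)$. Writing $\langle\cdot\rangle$ for the spatial mean, we get
$$|\partial^\beta v|\lesssim A|c|(\mu/r)^{|\beta|},\qquad\langle|v|\rangle\lesssim h^2|e|,\qquad\langle|\nabla v|\rangle\lesssim h|e|.\tag{17}$$
In particular $|v|\le1/2$, and $\langle|\nabla v|^2\rangle=-\langle v\Delta v\rangle\lesssim|e|$.

**Step 3: the perturbation.** For $i\in\mathbb Z^d$, the boxes $(jr,hi)+rQ$ with $j\in\mathbb Z$ tile the column $\mathbb R\times(hi+[0,r]^d)$. Call such a box a *grain* if it lies in $C^\varepsilon$. Let $\chi$ be an $\varepsilon$-cutoff for $C$. On $C$ put
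$$u'=u+\chi v+\sum_{\text{grains }z_1+rQ}A\,w\big((z-z_1)/r\big).$$

Let $\Omega'$ be the union of the grains of all active cells. It is a $\lambda'$-set. By (4) and (17), $|\partial^\beta u'|\lesssim A\mu^{\kappa/p}(\lambda')^{|\beta|}$ for $|\beta|\le3$. Since $\kappa/p<7\alpha/4$, (14) shows that $u'$ is $\lambda'$-regular.

At most $O((\ell/h)^d)$ grains of $C$ meet any given time. So (15) and (16) give the following rule. If $\|F(z_1+r\,\cdot)\|_Q\le Ar^{-2}\sigma b$ for every grain of $C$, then
$$\|F\|_{\Omega'\cap C}\lesssim\mu^{2\kappa}\,b\,|e|\,\ell^d.\tag{18}$$

**Step 4: the error on a grain.** Use the rescaled variable $(z-z_1)/r\in Q$. We have
$$u'=A(m+\xi+w),\qquad\xi=(u-u(z_0)+v)/A=O(\sigma).$$
Since $\Box v=-e-\Psi$, (14) gives
$$E(u')=Ar^{-2}\big(-\nu g(w)+G\big),$$
where
$$G=\big(\Box w+\nu f(w)-c\big)+c(1-\psi)+\nu\big[(m+\xi+w)^p-(m+w)^p\big]+O(r^2).$$
The last term comes from $\Box u-e=O(1)$. The third term is $O(\sigma\nu(|m|^s+\sigma^s+|w|^s))$, so by (3) its norm is $O(\sigma^2\mu^\kappa)$. The second term has norm $O(\sigma/\mu)$. Together with (2), this gives
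$$\|G\|_Q\lesssim\sigma\mu^{-20\kappa}.\tag{19}$$

Let $\omega'$ be the weight for $(u',\lambda')$. We claim the pointwise bound
$$\omega'|E(u')|\lesssim Ar^{-2}\Big(\nu|g(w)|+\mu^{10\kappa}(|G|+r^2)\Big).\tag{20}$$
This is clear at good points. At any other point there are two cases.

- If $|w|\le2/A$, then $\nu|g(w)|\lesssim\nu A^{-p}\le r^2$, and (20) follows.
- If $|w|>2/A$, then $u'$ has the sign of $w$, and $|u'|\ge1/2\ge\mu^{-\kappa}(\lambda')^\alpha$. The point is not good, so $E(u')$ also has the sign of $w$. Since $wg(w)\ge0$, this forces $|-\nu g(w)+G|\le|G|$, and (20) follows.

Recall that $g=0$ when $\iota=0$. From (3) and (18)–(20) we obtain
$$\|\omega'E(u')\|_{\Omega'\cap C}\lesssim\big(|\iota|\mu^{3\kappa}+\mu^{-8\kappa}\big)|e|\ell^d\lesssim\mu^{-7\kappa}\ell^d\inf_C\omega|E| .$$
The last inequality holds because $\omega=\mu^{10\kappa}$ on all of $C$ when $\iota\ne0$. Lemma 3(b) now proves assertion 1.

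By (14), $(\lambda')^{2+\alpha}\le Ar^{-2}\sigma\mu^{17/2+\kappa}$. Applying (18) to this constant, and then Lemma 3(b), proves assertion 2.

**Step 5: the error off the grains.** On $C\setminus\Omega'$,
$$E(u')=(E-\chi e)-\chi\Psi+v\,\Box\chi-2\nabla\chi\cdot\nabla v+\big((u+\chi v)^p-u^p\big).$$
We estimate the norms by Lemma 3(a) and (17).

- The term $E-\chi e=O(\varepsilon^2)+(1-\chi)e$ contributes $O(\varepsilon\ell^d)$.
- Since $r\le\varepsilon\ell$, the function $\Psi$ vanishes on $C^{2\varepsilon}\setminus\Omega'$. So $\chi\Psi$ contributes $O(\varepsilon\ell^d)$.
- The other three terms contribute $O((\varepsilon^{-6}h^2+\varepsilon^{-3}h+h^2)\ell^d)=O(\varepsilon\ell^d)$.

Each inactive cell also contributes $O(\varepsilon\ell^d)$. Lemma 3(b) proves assertion 3.

**Step 6: energy.** The blocks $Aw((z-z_1)/r)$ are supported in $\Omega'$ and have energy density $O((\lambda')^{2+2\alpha})$. By assertion 2 and (14), their total energy is $O(\mu^{9+\kappa}M)$.

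The energy density of $\chi v$ is $O(|\nabla v|^2+\varepsilon^{-6}|v|)$, and this majorant has mean $O(|e|)$. By Lemma 3, the functions $\chi v$ have total energy $O(M)$. This proves assertion 4. ∎

## 5. Iteration and proof of Theorem 1

One step gains only $\mu^{-5\kappa}$ in the error, while its energy cost carries a factor $\mu^{10}$. We therefore take many steps before increasing $\mu$. Put $B_0=2\cdot10^8$.

**Proposition 7.** *Let $u$ be $\mu^{B_0}$-regular with $\|E(u)\|_Q\le\mu^{-13}$, and put $\hat\mu=\mu^{26}$. There is a $\hat\mu^{B_0}$-regular $\hat u$ with $\hat u-u\in C_c^\infty(\operatorname{int}Q)$ and*
$$\|E(\hat u)\|_Q\le\hat\mu^{-13},\qquad\|\hat u-u\|_X\lesssim\mu^{-1/(p+1)}.$$

*Proof.* Let $T=339$ and $K=200T$. Starting from $(u_0,\Omega_0,\lambda_0)=(u,Q,\mu^{B_0})$, apply Proposition 6 $K$ times, with
$$\varepsilon_0=\mu^{-3B_0-T},\qquad\varepsilon_j=\mu^{-T}\quad(1\le j<K).$$
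These values are admissible because $3B_0+T<10^9<p/10^5$. We obtain triples $(u_j,\Omega_j,\lambda_j)$ with weighted errors $M_j$. Put $\hat u=u_K$.

*Regularity.* Since $K(4+8T)=184{,}144{,}800<B_0$, we have
$$\lambda_K=\mu^{25B_0+K(4+8T)}\le\hat\mu^{B_0}.$$
In particular $\lambda_j^\alpha\le\mu$ for every $j$.

*Error.* We have $M_0\le\mu^{-12}$. By assertion 1, $M_j\le\mu^{-12-j/200}$, so $\|E(\hat u)\|_{\Omega_K}\le\mu^{-T}$.

On $\Omega_j\setminus\Omega_{j+1}$ we have $E(\hat u)=E(u_{j+1})$. By assertion 3,
$$\|E(\hat u)\|_{\Omega_j\setminus\Omega_{j+1}}\lesssim\varepsilon_j\lambda_j^{2+\alpha}\|1\|_{\Omega_j}\le\mu^{-T}.$$
For $j=0$ the last inequality follows from the choice of $\varepsilon_0$. For $j\ge1$ it follows from assertion 2 and $\mu^9M_{j-1}\le1$. Summing over $j$ gives $\|E(\hat u)\|_Q\lesssim\mu^{-339}$. For large $\mu$ this is at most $\mu^{-338}=\hat\mu^{-13}$.

*Energy.* By assertion 4, $\sup_t\mathcal H[u_{j+1}-u_j]\le\mu^{10}\cdot\mu\cdot\mu^{-12}=\mu^{-1}$. The increments are supported in $Q$, so each has $X$-norm $O(\mu^{-1/(p+1)})$. Their number $K$ is an absolute constant. ∎

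**Proof of Theorem 1.** After a translation and a scaling, we may assume $Q\subset O$. Constants in this proof may also depend on $\bar u$.

Fix $z_*=(t_*,x_*)\in\operatorname{int}Q$, a function $\phi\in C_c^\infty(\mathbb R^{1+d})$ with $\phi(0)=1$, and $0<\theta<1$. Put
$$\Lambda=\mu^{25},\qquad\varrho=\Lambda^{-2/d},\qquad w_0=\theta\,\phi\big((z-z_*)/\varrho\big)\sin\big(\Lambda(t-x_1)\big).$$
We have $\Lambda^2\varrho^d=1$ and $\Lambda\varrho\to\infty$. So for large $\mu$, the function $w_0$ is supported in $\operatorname{int}Q$, and
$$\|w_0\|_X\asymp\|\partial_tw_0(t_*)\|_{L^2}\asymp\theta .$$

The function $u^{(0)}=\bar u+w_0$ is $\mu^{B_0}$-regular for large $\mu$. The sine is a free wave, so $E(u^{(0)})=O(\Lambda/\varrho)$. This error is supported in a ball of radius $O(\varrho)$. Hence
$$\|E(u^{(0)})\|_Q\lesssim\Lambda\varrho^{d-1}=\Lambda^{-1+2/d}\le\mu^{-15}.$$

Apply Proposition 7 repeatedly, with $\mu_k=\mu^{26^k}$. We obtain smooth functions $u^{(k)}$ with
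$$\|E(u^{(k)})\|_Q\le\mu_k^{-13},\qquad\|u^{(k+1)}-u^{(k)}\|_X\lesssim\mu_k^{-1/(p+1)}.$$
Thus $u^{(k)}-\bar u$ converges in $X$ to a function $w$ supported in $Q$. Convergence in $L^{p+1}$ lets us pass to the limit in the nonlinearity, so $\bar u+w$ solves (1) in $O$.

Finally, $\|w-w_0\|_X\lesssim\mu^{-1/(p+1)}$. Taking $\mu$ large in terms of $\theta$ gives $\|w\|_X\asymp\theta$. So $w$ is nonzero and as small as we wish. ∎

## 6. Proof of Theorem 2

The statement is modelled on the results of De Lellis and Székelyhidi for the Euler equations [DS]. Here it follows from Theorem 1 and supercritical scaling.

Let $w\in X$ be a nonzero solution supported in $Q$. Its energy $k=\mathcal H[w]$ is continuous and supported in $[0,2]$, and $I=\int k>0$. For $\lambda\ge1$, the solution $\lambda^\alpha w(\lambda(t-t_0),\lambda x)$ has energy
$$\lambda^{-a}k(\lambda(t-t_0)),\qquad a=d-2-2\alpha>0 .$$
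Call such a function of $t$ a *pulse*.

For $0\le\varphi\in C_c(\mathbb R)$, consider the finite sum of pulses
$$S(t)=\sum_{j\in\mathbb Z}\Big\lfloor\frac{\lambda^a}{NI}\,\varphi\Big(\frac j{N\lambda}\Big)\Big\rfloor\,\lambda^{-a}k\Big(\lambda t-\frac jN\Big).$$
As $N\to\infty$, the Riemann sums $(NI)^{-1}\sum_jk(y-j/N)$ tend to $1$ uniformly in $y$. The rounding error in $S$ is $O(N\lambda^{-a}\max k)$. So choosing first $N$ and then $\lambda$ large makes $S$ uniformly close to $\varphi$. Moreover, $S$ is supported within $2/\lambda$ of $\operatorname{supp}\varphi$.

Apply this to $(\varphi-2\eta)_+$ with accuracy $\eta$, taking $\lambda$ so large that $\varphi\ge\eta$ on $\operatorname{supp}S$. We obtain a finite sum of pulses with
$$\varphi-3\eta\le S\le\varphi .$$

Now start from $e$. At stage $j$, apply the last statement to the current remainder multiplied by a continuous compactly supported cutoff with values in $[0,1]$ and equal to $1$ on $[-j,j]$. Subtract the resulting sum. With $\eta$ small enough, the new remainder is continuous, nonnegative, and at most $2^{-j}$ on $[-j,j]$. Hence $e=\sum_ik_i$ locally uniformly, where each $k_i$ is a pulse.

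Let $w_i$ be the rescaled copy of $w$ with energy $k_i$, translated in space into the cube $(2i,0,\dots,0)+[0,1]^d$. These cubes are disjoint. So $u=\sum_iw_i$ is a locally finite sum and solves (1), and the energies add.

By Poincaré's inequality on each cube, the energy of a tail of the series also controls its $L^2$ norm. The series therefore converges in the energy norm, locally uniformly in time. Thus $u\in X$ and $\mathcal H[u]=e$. This proves (a).

For (b), take $e\equiv e_0$. Each $w_i$ is supported in a time interval of length at most $2$. Since the total energy never vanishes, infinitely many $w_i$ are supported in $\{t>0\}$. Changing the signs of any subset of these gives another solution in $X$, with the same energy and the same values for $t\le0$. Different subsets give different solutions. ∎
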